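\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{Hamilton Decompositions of Dense Regular\\ Oriented Graphs and Digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every sufficiently large $d$-regular oriented graph on $n$ vertices with $d>n/3$ decomposes into Hamilton cycles. This bound is sharp. It determines how far the bound $(3/8+\eps)n$, obtained by K\"uhn and Osthus in their proof of Kelly's conjecture, can be lowered. More generally, we characterise the large regular oriented graphs of degree at least $(1/4+\eps)n$ that have a Hamilton decomposition. In particular, for each large $d$, exactly three regular tripartite tournaments on $3d$ vertices have none.
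\end{abstract}

\section{Introduction}\label{sec:intro}

A Hamilton decomposition of a (di)graph is a partition of its edges into (directed) Hamilton cycles. Only regular (di)graphs can have one, and the basic extremal question is how large the degree must be for regularity to suffice. Here a digraph may contain both of the edges $uv$ and $vu$, an oriented graph contains at most one of them, and $d$-regular means that all in- and outdegrees equal $d$.

For large undirected graphs the answer is known. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} proved that every even degree $d\ge\lfloor n/2\rfloor$ suffices, as conjectured by Nash-Williams. For oriented graphs, the starting point is Kelly's conjecture from 1968 that every regular tournament has a Hamilton decomposition. K\"uhn and Osthus proved it for large tournaments in the following stronger form.

\begin{theorem}[\cite{KO13}]\label{thm:KO38}
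For every $\eps>0$ and all sufficiently large $n$, every $d$-regular oriented graph on $n$ vertices with $d\ge(3/8+\eps)n$ has a Hamilton decomposition.
\end{theorem}

Their proof applies to robust outexpanders, and below $3n/8$ a regular oriented graph need not be one. They left open whether $3/8$ is the right constant.

\begin{problem}\label{prob}
Which degree forces a Hamilton decomposition in a large regular oriented graph?
\end{problem}

For a single Hamilton cycle the threshold is about $n/4$. This was conjectured by Jackson~\cite{Jackson}, and Lo, Patel and Y\i ld\i z proved it first approximately~\cite{LPY1} and then exactly for large $n$~\cite{LPY2}. For decompositions, partite tournaments have served as test cases. K\"uhn and Osthus~\cite{KO14} decomposed large regular $r$-partite tournaments for $r\ge4$ and conjectured that the same is possible for $r=3$, where $d=n/3$. Granet~\cite{Granet} decomposed large regular bipartite tournaments and found a counterexample for $r=3$. Di Braccio, Lada, Patel, Pehova and Skokan~\cite{DLPPS} then showed that regular tripartite tournaments have approximate Hamilton decompositions. To our knowledge, the best bounds for Problem~\ref{prob} have thus been $n/3$ and $(3/8+o(1))n$. Our main result shows that the lower bound is correct and lists the extremal examples.

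\begin{theorem}\label{thm:third}
There exists $n_0$ such that every $d$-regular oriented graph on $n\ge n_0$ vertices with $d\ge n/3$ has a Hamilton decomposition, unless $n=3d$ and it is isomorphic to one of the three tripartite tournaments in Proposition~\ref{prop:examples}.
\end{theorem}

In particular, the tripartite conjecture of K\"uhn and Osthus holds for each large order with exactly three exceptions. All three fail for the same reason. Call a non-spanning directed cycle $T$ of $G$ \emph{locked} if every $1$-factor of $G$ that contains an edge of $T$ contains all of $T$. An edge of a locked cycle lies in no Hamilton cycle. We show that locked triangles are the only obstruction in essentially the whole range of Jackson's conjecture.

\begin{theorem}\label{thm:quarter}
For every $\eps>0$ there exists $n_0$ such that the following holds for every $d$-regular oriented graph $G$ on $n\ge n_0$ vertices with $d\ge(1/4+\eps)n$. If $G$ has no locked triangle, then it has a Hamilton decomposition. Otherwise $d\le n/3$, and $G$ has $d-1$ edge-disjoint Hamilton cycles.
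\end{theorem}

So in this range $G$ has a Hamilton decomposition if and only if each of its edges lies in a Hamilton cycle. Two disjoint regular tournaments show that the constant $1/4$ in Theorem~\ref{thm:quarter} cannot be lowered.

For digraphs, K\"uhn and Osthus~\cite{KO14} showed that $d\ge(1/2+\eps)n$ suffices. We go below this bound under a connectivity condition. Call a graph or digraph \emph{$\xi$-cut-dense} if $e(U,V\setminus U)\ge\xi|U||V\setminus U|$ for every subset $U$ of its vertex set $V$.

\begin{theorem}\label{thm:digraph}
For all $\eps,\xi>0$ there exists $n_0$ such that the following holds for every $\xi$-cut-dense $d$-regular digraph $G$ on $n\ge n_0$ vertices with $d\ge(1/3+\eps)n$. If $G$ has no locked $2$-cycle, then it has a Hamilton decomposition. Otherwise $d\le n/2$, and $G$ has $d-1$ edge-disjoint Hamilton cycles.
\end{theorem}

Our starting point is the method of Lo, Patel and Y\i ld\i z~\cite{LPY1}, developed further in~\cite{LPY2}. They partition the vertices twice, once as tails and once as heads, so that almost all edges lie in a few bipartite expanders. They then balance the partition by a path system made of the remaining edges, and build a Hamilton cycle by identifying the two sides of each expander. We need to do this $d$ times while using every edge exactly once.

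The outline of absorbing, decomposing approximately and covering the leftover goes back to~\cite{KO13}. Assigning exceptional edges to the cycles in advance appears in~\cite{CKLOT,Granet}, and Step~3 of the proof of Theorem~\ref{thm:complete} is in the spirit of the approximate decompositions in~\cite{GGKLO}. The main new steps are an exact decomposition of the exceptional edges into balancing path systems, and an absorber that reduces the end of the proof to the K\"uhn--Osthus theorem, used as a black box.

The extremal examples are described next. Section~\ref{sec:prelim} contains tools and a sketch of the proof. Section~\ref{sec:part} sets up the partitions, Section~\ref{sec:bal} constructs the balancing path systems, and Section~\ref{sec:ham} extends them to a Hamilton decomposition. The three theorems are proved in Section~\ref{sec:main}, and Section~\ref{sec:conc} lists what remains open.

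\subsection{Digraphs with locked cycles}

Take disjoint sets $P_1,P_2,P_3$ of size $d\ge3$, with all edges from $P_i$ to $P_{i+1}$ (indices modulo~$3$), and fix $v_i\in P_i$. Obtain $G_1(d)$, $G_2(d)$ and $G_3(d)$ by reversing the edges that have, respectively, both ends, exactly one end, and at least one end in $\{v_1,v_2,v_3\}$. The first of these is Granet's counterexample~\cite{Granet}.

\begin{proposition}\label{prop:examples}
The digraphs $G_1(d),G_2(d),G_3(d)$ are pairwise non-isomorphic $d$-regular tripartite tournaments, each with a locked triangle. There is also a $d$-regular digraph on $2d$ vertices with a locked $2$-cycle.
\end{proposition}

\begin{proof}
In each case the reversed edges have equal in- and outdegree at every vertex, so regularity is preserved. The sets $P_i'=P_i\setminus\{v_i\}$ are the non-trivial classes of vertices with identical in- and outneighbourhoods, and $v_i$ is the only other vertex not adjacent to $P_i'$. Hence the directions of the edges at the $v_i$ distinguish the three digraphs.

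Let $T$ be the triangle on $v_1,v_2,v_3$. In $G_1(d)$ put $X_i=P_i$ and $Y_i=P_{i+1}$. In the other two put $X_i=P_i'\cup\{v_{i-1}\}$ and $Y_i=P_{i+1}'\cup\{v_{i-1}\}$. The edges that go from $X_i$ to $Y_i$ for some $i$ are exactly those outside $T$. As $|X_i|=|Y_i|$, a $1$-factor contains the edge of $T$ with tail in $X_i$ if and only if it contains the edge of $T$ with head in $Y_i$. So $T$ is locked.

For the last statement, take sets $A,B$ of size $d-1$ joined completely in both directions, and a $2$-cycle on new vertices $u,v$. Add all edges from $A$ to $u$, from $u$ to $B$, from $B$ to $v$ and from $v$ to $A$. The same argument applies with $X_1=A\cup\{u\}$, $Y_1=B\cup\{u\}$, $X_2=B\cup\{v\}$ and $Y_2=A\cup\{v\}$.
\end{proof}

\section{Notation and preliminaries}\label{sec:prelim}

We write $\delta^0(G)$ and $\Delta^0(G)$ for the minimum and maximum of all in- and outdegrees of a digraph $G$. For $A,B\subseteq V(G)$, we let $e(A,B)$ be the number of edges from $A$ to $B$, and $G[A,B]$ the bipartite graph that these edges form between disjoint copies of $A$ and $B$. We identify a subdigraph $F$ with its edge set, so $|F|$ counts its edges and $V(F)$ is the set of their ends.

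A \emph{path system} is an acyclic digraph $Q$ with $\Delta^0(Q)\le1$. A vertex is \emph{out-free} in $Q$ if it is not the tail of an edge of $Q$, and \emph{in-free} if it is not the head of one. A path system \emph{on} a vertex set may use auxiliary edges, which are regarded as distinct from the edges of the digraph under discussion.

We write $x\ll y$ if $x$ is positive and sufficiently small in terms of $y$. Hierarchies of constants are chosen from right to left. We write $x=y\pm z$ for $|x-y|\le z$. An event holds \emph{whp} if its probability tends to $1$ as the number of vertices grows.

\subsection{Tools}

A \emph{circulation} assigns real numbers, of either sign, to the arcs of a network so that inflow equals outflow at each node. A \emph{rounding} of a circulation $f$ is a circulation whose value on every arc $e$ is $\lfloor f(e)\rfloor$ or $\lceil f(e)\rceil$. The following use of flow integrality is familiar from Baranyai's theorem~\cite{Baranyai}.

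\begin{lemma}\label{lem:round}
Every circulation has a rounding. For each $m\in\mathbb N$, an integer circulation $f$ is a sum of $m$ roundings of $f/m$.
\end{lemma}

\begin{proof}
The first statement is the integrality theorem for circulations. For the second, take a rounding $f_1$ of $f/m$. If $m>1$, then $(f-f_1)/(m-1)$ lies between $\lfloor f/m\rfloor$ and $\lceil f/m\rceil$ on every arc, and we use induction.
\end{proof}

\begin{theorem}[Alon~\cite{Alon}; see {\cite[Section 5.5]{AS}}]\label{thm:Alon}
Let $1/\Delta\ll\eta$. Every digraph $G$ with $\Delta^0(G)\le\Delta$ decomposes into at most $(1+\eta)\Delta$ path systems.
\end{theorem}

This is usually stated for $\Delta$-regular digraphs, and every $G$ as above is contained in one.

Besides Chernoff's bound we use McDiarmid's inequality~\cite{McD}. If $X$ is a function of independent random variables, and changing the $j$th of them changes $X$ by at most $c_j$, then
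$\mathbb P(|X-\mathbb EX|\ge t)\le2\exp(-2t^2/\sum_jc_j^2)$.

\subsection{Robust expanders}

A digraph on $n$ vertices is a \emph{robust $(\nu',\tau)$-outexpander} if, for every set $S$ with $\tau n\le|S|\le(1-\tau)n$, at least $|S|+\nu'n$ vertices have at least $\nu'n$ inneighbours in $S$.

\begin{theorem}[\cite{KOT,KO13}]\label{thm:robust}
Let $1/n\ll\nu'\ll\tau\ll\gamma$, and let $G$ be a robust $(\nu',\tau)$-outexpander on $n$ vertices with $\delta^0(G)\ge\gamma n$. Then $G$ has a Hamilton cycle. If $G$ is regular, then it has a Hamilton decomposition.
\end{theorem}

We mostly work with cut-density, which is easier to maintain. Note that a $\nu$-cut-dense graph on $N$ vertices has minimum degree at least $\nu(N-1)$.

\begin{lemma}\label{lem:cut}
Let $B$ be a $\nu$-cut-dense graph on $N$ vertices.
\begin{itemize}
\item[\rm(i)] Let $1/N\ll\rho\ll\nu$. If $B'$ differs from $B$ in at most $\rho N$ vertices and $\rho N^2$ edges, and $\delta(B')\ge\nu N/2$, then $B'$ is $\nu/4$-cut-dense.
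\item[\rm(ii)] Fix $q\in(0,1]$ and keep each edge independently with probability $q$. Whp the resulting graph is $q\nu/2$-cut-dense and each vertex $v$ has degree $qd_B(v)\pm N^{2/3}$.
\item[\rm(iii)] There is $\nu'>0$, depending only on $\nu$, such that the following holds for all fixed $p\in(0,1]$ and $C$. Split $V(B)$ into blocks of size at most $C$. Let $Z$ be a random set that contains each vertex with probability $p$ and meets different blocks independently. Then whp $B[Z]$ is $\nu'$-cut-dense, $|Z|=pN\pm N^{2/3}$, and each $v\in V(B)$ has $pd_B(v)\pm N^{2/3}$ neighbours in $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider a cut of $B'$ with smaller side $S$. If $|S|\le\nu N/8$, then each vertex of $S$ has at least $3\nu N/8$ neighbours outside $S$. Otherwise the corresponding cut of $B$ has at least $\nu^2N^2/20$ edges, and the changes are negligible in comparison.

(ii) A cut whose smaller side has size $s$ loses the required density with probability at most $\exp(-q\nu sN/16)$, and there are at most $N^s$ such cuts. The degrees follow from Chernoff's bound.

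(iii) Fix a vertex $x$ and put $S_1=N_B(x)$. Obtain $S_{j+1}$ from $S_j$ by adding all vertices with at least $\nu^2N/8$ neighbours in $S_j$. If at least $\nu N/2$ vertices lie outside $S_j$, then at least $\nu^2N^2/4$ edges leave $S_j$, so $|S_{j+1}|\ge|S_j|+\nu^2N/8$. Otherwise $S_{j+1}=V(B)$. By induction on $j$ and the pigeonhole principle, there are therefore $\ell_0,c>0$ depending only on $\nu$ such that any two vertices are joined by at least $cN^{\ell-1}$ walks of length $\ell$, for some $\ell\le\ell_0$.

Only $O(N^{\ell-2})$ of these walks repeat a vertex or have two internal vertices in one block. By McDiarmid's inequality, whp the size and degree estimates hold, and any two vertices are joined, for some $\ell\le\ell_0$, by at least $c|Z|^{\ell-1}/2$ paths of length $\ell$ with interior in $Z$. Give weight $|Z|^{1-\ell}$ to each path of length $\ell\le\ell_0$ in $B[Z]$. Each pair of vertices of $Z$ is joined by paths of total weight at least $c/2$, and each edge lies in paths of total weight at most $2\ell_0^2$. So we can take $\nu'=c/(4\ell_0^2)$.
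\end{proof}

In particular, by (i), cut-density survives the deletion of few vertices and of a subgraph of small maximum degree. Call a bipartite graph $B$ on $N$ vertices a \emph{$(\nu,\rho)$-expander} if it is $\nu$-cut-dense and $\Delta(B)-\delta(B)\le\rho N$. Suppose its classes $X,Y$ have equal size and $\phi:Y\to X$ is a bijection. Following~\cite{LPY1}, the \emph{identification} of $B$ along $\phi$ is the digraph on $X$ with an edge $x\phi(y)$, possibly a loop, for every edge $xy$ of $B$. Its Hamilton cycles correspond to perfect matchings of $B$.

\begin{lemma}\label{lem:ident}
Let $1/N\ll\rho\ll\nu$, and let $J$ be an identification of a $(\nu,\rho)$-expander $B$ on $N$ vertices. Then $J$ has a Hamilton cycle. If $B$ is regular and $J$ has no loops, then $J$ has a Hamilton decomposition.
\end{lemma}

\begin{proof}
Choose $\rho\ll\nu'\ll\tau\ll\nu$ and put $h=N/2$. After deleting loops we have $\delta^0(J)\ge\nu h$. Let $S\subseteq X$ with $\tau h\le|S|\le(1-\tau)h$, and let $R$ be the set of vertices of $Y$ with at least $2\nu'h$ neighbours in $S$. Then $e(S,Y\setminus R)\le2\nu'h^2$. If $|R|<|S|+\nu'h$, then also
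\[
e(X\setminus S,R)\le\Delta(B)|R|-\delta(B)|S|+2\nu'h^2\le5\nu'h^2 .
\]
So at most $7\nu'h^2<\nu\tau^2h^2$ edges leave $S\cup R$, contradicting cut-density. Hence $J$ without its loops is a robust $(\nu',\tau)$-outexpander, and Theorem~\ref{thm:robust} applies.
\end{proof}

\subsection{Sketch proof}

We think of the $d$ Hamilton cycles as colours.

\medskip\noindent\textbf{The partition.} We find partitions $V_{1*},\dots,V_{k*}$ and $V_{*1},\dots,V_{*k}$ of $V(G)$ such that each $G[V_{i*},V_{*i}]$ is cut-dense and few edges lie outside these graphs. The latter edges are called bad. For Theorem~\ref{thm:quarter} we have $k\le3$.

\medskip\noindent\textbf{Colouring the bad edges.} In each colour the bad edges must compensate for the differences $|V_{i*}|-|V_{*i}|$, and they must contain no cycle. Flow integrality alone achieves the first requirement. For the second, we begin by splitting the bad edges into acyclic subdigraphs. Two of them are large and come from random signs. The others have bounded degree and correct all errors exactly. For $k\le3$ this fails only when the bad edges form a single locked cycle.

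\medskip\noindent\textbf{Completing the colours.} We cut the expanders into small pairs $(A_p,B_p)$. For each pair we prepare $m$ colours as spanning systems of paths from $B_p$ to $A_p$, all with the \emph{same} pairing of ends. These colours then give the same identification of the pair, so Theorem~\ref{thm:robust} lets them absorb an $m$-regular expander between $A_p$ and $B_p$. The other colours are used to cover all edges outside the pairs. What remains in each pair is then automatically $m$-regular.

\section{Partitions of regular digraphs}\label{sec:part}

We use the language of~\cite{LPY1}, with some additions.

\begin{definition}
A \emph{$k^2$-partition} of a vertex set is a partition into possibly empty sets $V_{ij}$ with $i,j\in[k]$. Put $V_{i*}=\bigcup_jV_{ij}$ and $V_{*j}=\bigcup_iV_{ij}$. An edge from $V_{i*}$ to $V_{*j}$ has \emph{type} $ij$. It is \emph{good} if $i=j$ and \emph{bad} otherwise. For an edge set $F$, define $\dv(F)\in\mathbb Z^k$ by
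\[
\dv(F)_i=|\{uv\in F:u\in V_{i*}\}|-|\{uv\in F:v\in V_{*i}\}| .
\]
Put $b=(|V_{i*}|-|V_{*i}|)_{i\in[k]}$. A path system $Q$ is \emph{balanced} if $\dv(Q)=b$.
\end{definition}

Good edges contribute nothing to $\dv$. A path system is balanced if and only if, for each $i$, it has as many out-free vertices in $V_{i*}$ as in-free vertices in $V_{*i}$. Counting degrees as in~\cite{LPY1} gives
\begin{equation}\label{eq:div}
\dv(F)=mb\quad\text{for every spanning $m$-regular multidigraph $F$.}
\end{equation}
For $i\neq j$, we call the set of all edges of $G$ of type $ij$ a \emph{pool}.

\begin{definition}
Let $G$ be a $d$-regular digraph on $n$ vertices. A $k^2$-partition of $V(G)$ is a \emph{$(\nu,\rho,\theta_0,\theta)$-partition} if
\begin{itemize}
\item[\rm(P1)] $|V_{i*}|,|V_{*i}|\ge d-\sqrt\rho\,n$ for all $i$;
\item[\rm(P2)] each $G[V_{i*},V_{*i}]$ is $\nu$-cut-dense;
\item[\rm(P3)] there are at most $\rho n^2$ bad edges;
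\item[\rm(P4)] every pool is either \emph{small}, with at most $\theta_0n$ edges, or \emph{large}, with at least $\theta n$ edges.
\end{itemize}
\end{definition}

If $d\ge\alpha n$ and $\rho\ll\alpha$, then $k\le2/\alpha$ by (P1), and $|b_i|\le\rho n/\alpha$ by \eqref{eq:div} and (P3). Moreover, by (P2), every vertex is the tail of at least $\nu d$ good edges and the head of at least $\nu d$ good edges.

The next lemma is a version of the structure theorems in~\cite{KLOS,LPY2}. The functions implicit in its hierarchy may be prescribed arbitrarily in advance. The constants then come from a finite list that does not depend on $G$.

\begin{lemma}\label{lem:structure}
Let $1/n\ll\alpha$. Every $d$-regular digraph $G$ on $n$ vertices with $d\ge\alpha n$ has a $(\nu,\rho,\theta_0,\theta)$-partition for some $1/n\ll\rho\ll\theta_0\ll\theta\ll\nu\ll\alpha$.
\end{lemma}

\begin{proof}
Put $M=\lfloor2/\alpha\rfloor$ and fix $1/n\ll\rho_1\ll\dots\ll\rho_{M+1}\ll\alpha$. Let $B=G[V(G),V(G)]$. Call a partition of $V(B)$ into $k\le M+1$ parts \emph{admissible} if each part has at least $\alpha^2n/4$ vertices and at most $\rho_kn^2$ edges join different parts. The trivial partition is admissible.

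Consider a part of an admissible partition. Its larger side contains a vertex with at most $\sqrt{\rho_k}\,n$ neighbours outside the part, so its other side has at least $d-\sqrt{\rho_k}\,n$ vertices. Thus both sides have at least this size, and $k\le M$.

Choose an admissible partition with $k$ as large as possible and, subject to this, with as few crossing edges as possible. Moving one vertex keeps all parts large enough, so every vertex has at least $d/k\ge\alpha^2n/2$ neighbours in its own part. Hence a cut of a part has density at least $\alpha^2/8$ if one of its sides has fewer than $\alpha^2n/4$ vertices. Every other cut of a part has more than $(\rho_{k+1}-\rho_k)n^2$ edges, by the maximality of $k$. Let $V_{i*}$ and $V_{*i}$ be the two sides of the $i$th part, and put $V_{ij}=V_{i*}\cap V_{*j}$. Then (P1)--(P3) hold with $\rho=\rho_k$ and $\nu=\rho_{k+1}/2$.

Finally, fix a hierarchy of $M^2+2$ constants between $\rho$ and $\nu$. There are fewer than $M^2$ pools, so some two consecutive constants $\theta_0\ll\theta$ satisfy (P4).
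\end{proof}

The small pools need individual attention. Join $i,j\in[k]$ if the pool of type $ij$ or $ji$ is large, and call the components of the resulting graph \emph{clusters}. Form a multidigraph on the clusters, in which each edge of type $ij$ in a small pool goes from the cluster of $i$ to the cluster of $j$. A \emph{bundle} is a set of edges of $G$ that forms a directed cycle, possibly a loop, in this multidigraph. A bundle has at most $k$ edges. We call the partition \emph{splittable} if the edges of the small pools can be partitioned into bundles that are acyclic in $G$.

\begin{lemma}\label{lem:bundles}
Let $G$ and its partition be as in Lemma~\ref{lem:structure}. Suppose that $k\le2$, or that $k=3$ and $G$ is oriented. If the partition is not splittable, then the bad edges form a directed cycle of length $k$ in $G$, and their types form a directed cycle on $[k]$.
\end{lemma}

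\begin{proof}
Sum the coordinates of $\dv(G)$ over a cluster. The result is divisible by $d$, by \eqref{eq:div}. The large pools contribute zero and the small pools contribute less than $d$ in absolute value, so the sum is zero. Hence every cluster has equal in- and outdegree, and the edges of the small pools can be partitioned into bundles.

Choose such a partition with as few bundles containing a cycle of $G$ as possible, and let $T$ be one of these bundles. By our assumption on $k$ and $G$, it is a cycle of length $k$ in $G$, and there are $k$ clusters. So no pool is large. Suppose there is another bundle $D$. Exchanging two edges of the same type between $T$ and $D$ gives two bundles. The new $T$ is acyclic, because any $k-1$ edges of a cycle determine the last one.

If $k=2$, then such an exchange is possible. The new $D$ is acyclic too, since it contains one edge of $T$ but not the other. This contradicts minimality.

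Now let $k=3$. If $|D|=2$, then $D$ shares a type with $T$, and an exchange again contradicts minimality. If $D$ has the three types opposite to those of $T$, we regroup $T\cup D$ into three bundles of size two, which are acyclic. So we may assume $T=\{e,f,g\}$ and $D=\{e',f',g'\}$, with corresponding edges of equal type. By minimality, both $\{e,f',g'\}$ and $\{e',f,g'\}$ are triangles. Write $e=uv$. Then $f\in\{vx,xu\}$ and $g'\in\{vx',x'u\}$ for distinct vertices $x,x'\notin\{u,v\}$. Thus $f$ and $g'$ are disjoint, or share their tail, or share their head. They cannot lie in a common directed triangle, a contradiction.

Hence $T$ contains all the bad edges.
\end{proof}

\section{Decomposing the bad edges into balancing path systems}\label{sec:bal}

The aim of this section is Lemma~\ref{lem:skeleton}. We first observe that an acyclic digraph with the correct value of $\dv$ is easy to decompose.

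\begin{lemma}\label{lem:flow}
Let $F$ be an acyclic digraph with a $k^2$-partition, and suppose that $\Delta^0(F)\le m$ and $\dv(F)=mb$. Then $F$ decomposes into $m$ balanced path systems, each with at most $|F|/m+k$ edges.
\end{lemma}

\begin{proof}
Take a network with a node $o$, nodes $i,i^+,i^-$ for $i\in[k]$, and nodes $v^+,v^-$ for each vertex $v$. Send one unit along $u^+v^-$ for each $uv\in F$. Send $d_F^+(v)$ along $i^+v^+$ for $v\in V_{i*}$, and $d_F^-(v)$ along $v^-i^-$ for $v\in V_{*i}$. Give the arcs $ii^+$ and $i^-i$ the values that ensure conservation at $i^+$ and $i^-$, and send $mb_i$ along $oi$. This is an integer circulation $f$.

By Lemma~\ref{lem:round}, it is a sum of $m$ roundings of $f/m$. These partition $F$ into sets $Q$ with $\Delta^0(Q)\le1$ and $\dv(Q)=b$. The arcs $ii^+$ give the bound on $|Q|$.
\end{proof}

Next we split a digraph evenly into two acyclic parts.

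\begin{lemma}\label{lem:signs}
Let $1/n\ll\mu\ll\theta,\lambda,1/k$. Let $\Gamma$ be a digraph on $n$ vertices in which all vertices outside a set $W$, with $|W|\le\mu n$, meet at most $\mu n$ edges. Let $S$ be a set of at most $2k$ vertices spanning no edge of $\Gamma$. Let $\mathcal F$ be a family of at most $2k^2$ subdigraphs of $\Gamma$, each with at least $\theta n/4$ edges. Then $\Gamma$ decomposes into two subdigraphs, each of which, say $\Gamma'$, has the following properties.
\begin{itemize}
\item[\rm(i)] The union of $\Gamma'$ and any acyclic digraph on $S$ is acyclic.
\item[\rm(ii)] $|F\cap\Gamma'|=(1/2\pm\lambda)|F|$ for all $F\in\mathcal F$.
\item[\rm(iii)] $d^+_{F\cap\Gamma'}(v)\le d^+_F(v)/2+4\mu n$ for all $v$ and all $F\in\mathcal F\cup\{\Gamma\}$, and likewise for indegrees.
\end{itemize}
\end{lemma}

\begin{proof}
Order the vertices, starting with $S$ and continuing with $W\setminus S$. Say that an edge is \emph{owned} by its later end. Each vertex owns at most $3\mu n$ edges. Independently for each vertex, toss a fair coin to decide which of the two parts receives its owned inedges, and put its owned outedges in the other part.

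Consider a cycle as in (i) that is not contained in $S$. Its latest vertex lies outside $S$ and owns both its inedge and its outedge on the cycle. These edges lie in different parts, a contradiction. This proves (i).

By McDiarmid's inequality with $\sum_jc_j^2\le3\mu n|F|$, property (ii) fails for a given $F$ with probability at most $2\exp(-\lambda^2\theta/(6\mu))$. The outedges of $v$ that $v$ does not own have distinct owners, and the same holds for inedges. So (iii) holds whp, by Chernoff's bound.
\end{proof}

In the main lemma of this section we also colour all edges at a small set $W$. For use in the absorber, we make some colours avoid prescribed sets $Z_a$.

\begin{lemma}\label{lem:skeleton}
Let $1/n\ll\rho\ll\mu\ll1/L\ll\theta_0\ll\theta\ll\nu\ll\alpha$. Let $G$ be a $d$-regular digraph on $n$ vertices with $d\ge\alpha n$ and with a splittable $(\nu,\rho,\theta_0,\theta)$-partition. Let $W$ be a set of at most $\mu n$ vertices containing every vertex that meets more than $\mu n$ bad edges. Let $Z_1,\dots,Z_L\subseteq V(G)\setminus W$ have size at most $2n/L$, with no vertex in more than two of them. Suppose that each $Z_a$ meets at most $5|P|/L$ edges of each large pool $P$.

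Then the set of edges that are bad or meet $W$ decomposes into balanced path systems $Q_1,\dots,Q_d$ such that
\begin{itemize}
\item[\rm(i)] no vertex of $W$ is in-free or out-free in any $Q_c$;
\item[\rm(ii)] $|V(Q_c)|\le5\mu n$ for all $c$;
\item[\rm(iii)] there are disjoint sets $I_1,\dots,I_L\subseteq[d]$ of size $\lceil n/L^2\rceil$ with $V(Q_c)\cap Z_a=\emptyset$ for all $c\in I_a$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $C\in\mathbb N$ and $\lambda,\sigma$ with $\theta_0\ll1/C\ll\theta\ll\lambda\ll\sigma\ll\nu$. Let $\Gamma$ consist of the bad edges and the edges inside $W$. Then
\begin{equation}\label{eq:Gamma}
\Delta^0(\Gamma)\le(1-\nu/2)d,\qquad|\Gamma|\le2\mu^2n^2,\qquad\dv(\Gamma)=db.
\end{equation}
Put $s=\lfloor\sigma d/C\rfloor$, and write $d-sC=d_1+d_2$ with integers $d_1,d_2$ differing by at most one. We will decompose $\Gamma$ into acyclic digraphs $E_1,E_2,F_1,\dots,F_s$. Each $E_j$ will supply $d_j$ colours and each $F_g$ will supply $C$ colours.

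\medskip\noindent\emph{Step 1: the number of edges from each pool.}
For a vector $x=(x_P)$ indexed by the large pools, define $\dv(x)$ by counting an edge of $P$ with multiplicity $x_P$. If $\dv(x)$ is integral, then Lemma~\ref{lem:round} lets us round the entries of $x$ without changing $\dv(x)$.

Partition the edges of the small pools into acyclic bundles. There are at most $k^2\theta_0n\le s/2$ of them. Add empty sets to obtain a list $D_1,\dots,D_s$. The coordinates of $\dv(D_g)$ sum to zero on each cluster. By routing along a spanning tree of each cluster, we find an integer vector $r_g$ with $\dv(r_g)=\dv(D_g)$ and $|r_{g,P}|\le|D_g|$ for all $P$. Put $N_P=|P|+\sum_gr_{g,P}$. Then $\dv(N)=db$ and $N_P=|P|\pm k^2\theta_0n$.

Round $CN/d$ to a vector $x$ with $\dv(x)=Cb$. Round $d_1N/d$ to a vector $y_1$ with $\dv(y_1)=d_1b$. Put $y_2=N-sx-y_1$ and $x_g=x-r_g$. Then $\dv(y_2)=d_2b$ and $\dv(x_g)+\dv(D_g)=Cb$. Since $|P|\ge\theta n$ and $s\le n/C$, every large pool $P$ satisfies
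\begin{equation}\label{eq:numbers}
x_{g,P}=(1\pm\lambda)\frac{C|P|}d,\qquad y_{j,P}=\Big(\frac{1-\sigma}2\pm\lambda\Big)|P|,\qquad y_{1,P}+y_{2,P}+\sum_gx_{g,P}=|P|.
\end{equation}

\medskip\noindent\emph{Step 2: two large acyclic parts.}
Apply Lemma~\ref{lem:signs} to $\Gamma$ without the small pools, with $S=\emptyset$ and with $\mathcal F$ the family of large pools. We obtain acyclic digraphs $\Gamma_1,\Gamma_2$ with
\[
\Delta^0(\Gamma_j)\le(1-\nu/2)d/2+4\mu n\le d_j .
\]
By \eqref{eq:numbers}, the surplus $|P\cap\Gamma_j|-y_{j,P}$ equals $(\sigma/2\pm2\lambda)|P|$, so it is positive. The two surpluses sum to $\sum_gx_{g,P}$. Hence we can write $x_{g,P}=u_{g,P,1}+u_{g,P,2}$ with non-negative integers such that $\sum_gu_{g,P,j}=|P\cap\Gamma_j|-y_{j,P}$.

\medskip\noindent\emph{Step 3: the parts of bounded degree.}
Assign an index $a(g)\in[L]$ to each $g$, distributing the $g$ with $D_g=\emptyset$ as evenly as possible. For $g=1,\dots,s$ in turn, we form $F_g$ from $D_g$ and $u_{g,P,j}$ unused edges of each $P\cap\Gamma_j$, as follows.

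Let $P_j$ be the set of unused edges of $P\cap\Gamma_j$ that avoid $Z_{a(g)}$ and do not lie inside $V(D_g)$. Then $|P_j|\ge(1/2-2\sigma)|P|$. Apply Lemma~\ref{lem:signs} to the union of all the $P_j$, with $S=V(D_g)$ and with $\mathcal F$ the family of these sets. Keep the first of the two parts. This gives subsets $P_j'\subseteq P_j$ whose union with $D_g$ is acyclic, and which satisfy
\[
|P_j'|\ge(1/4-2\sigma)|P|,\qquad d^+_{P_j'}(v)\le d^+_P(v)/4+6\mu n
\]
for all $v$, and likewise for indegrees.

Give every edge of $P_j'$ the weight $w=u_{g,P,j}/|P_j'|\le1$. Regard these weights as a flow from a source, through the tails and then the heads, to a sink, and back to the source. A rounding selects exactly $u_{g,P,j}$ edges, of which at most $w\,d^+_{P_j'}(v)+1$ leave $v$ and at most $w\,d^-_{P_j'}(v)+1$ enter $v$. Let $F_g$ consist of $D_g$ and all selected edges. It is acyclic and $\dv(F_g)=Cb$. By \eqref{eq:Gamma} and \eqref{eq:numbers},
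\[
d^+_{F_g}(v)\le3k^2+(1+10\sigma)\frac Cd\big(d^+_\Gamma(v)+24k^2\mu n\big)\le C,
\]
and likewise for indegrees.

At the end, let $E_j$ be the unused part of $\Gamma_j$. It has $y_{j,P}$ edges in each large pool $P$ and its other edges are good, so $\dv(E_j)=d_jb$. Apply Lemma~\ref{lem:flow} to $E_1,E_2,F_1,\dots,F_s$. This decomposes $\Gamma$ into $d$ balanced path systems $Q_c$, each with at most $3|\Gamma|/d+2k\le\mu n$ edges. For each $a$, at least $\sigma d/(4L)\ge\lceil n/L^2\rceil$ of them come from an $F_g$ with $D_g=\emptyset$ and $a(g)=a$. These avoid $Z_a$, and we choose $I_a$ among them.

\medskip\noindent\emph{Step 4: the remaining edges at $W$.}
Consider each $w\in W$ in turn. Put $h=d-d^+_\Gamma(w)\ge\nu d/2$. There are $h$ uncoloured edges $wv$, all good and with $v\notin W$. There are also $h$ colours in which $w$ is out-free. Call $wv$ and $c$ \emph{incompatible} if $v$ lies in the current $V(Q_c)$, or if $c\in I_a$ and $v\in Z_a$ for some $a$.

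Throughout this step $|V(Q_c)|\le2\mu n+3|W|\le5\mu n$. So a colour is incompatible with at most $5\mu n+2n/L$ of the edges. A vertex outside $W$ meets at most $3\mu n$ edges that are bad or meet $W$. So an edge is incompatible with at most $3\mu n+2\lceil n/L^2\rceil$ colours. Both bounds are less than $h/2$. By Hall's theorem, we can match the edges to compatible colours. Treat the uncoloured inedges of $w$ in the same way.

Each added edge is good and has an end that is new to its path system. Hence the $Q_c$ remain balanced path systems, and (i)--(iii) hold at the end.
\end{proof}

\section{Hamilton decompositions from partitions}\label{sec:ham}

We begin with a single cycle. The following is essentially the identification argument of~\cite{LPY1,LPY2}.

\begin{lemma}\label{lem:ham}
Let $1/N\ll\rho\ll\nu$. Let $H$ be a digraph with a $k^2$-partition, and let $Q$ be a balanced path system on $V(H)$. Let $X_i$ be the set of out-free vertices in $V_{i*}$, and $Y_i$ the set of in-free vertices in $V_{*i}$. Suppose that each $H[X_i,Y_i]$ is a $(\nu,\rho)$-expander on at least $N$ vertices. Suppose also that the pairs $ij$ with $X_i\cap Y_j\ne\emptyset$ form a connected graph on $[k]$. Then $Q$ can be extended to a Hamilton cycle by good edges of $H$.
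\end{lemma}

\begin{proof}
We have $|X_i|=|Y_i|$, so Lemma~\ref{lem:ident} gives a perfect matching $M_i$ in each $H[X_i,Y_i]$. Then $Q\cup M_1\cup\dots\cup M_k$ is a $1$-factor.

Consider each $i$ in turn. Deleting $M_i$ breaks the cycles that use it into paths from $Y_i$ to $X_i$, possibly trivial ones. These paths define a bijection $\phi:Y_i\to X_i$. Replace $M_i$ by the matching that corresponds to a Hamilton cycle in the identification along $\phi$. This merges those cycles into one and leaves all other cycles unchanged.

Vertices on a common cycle remain on a common cycle. So in the end each $X_i\cup Y_i$ lies on one cycle, and by connectivity it is the same cycle for all $i$. As $Q$ is acyclic, there is no other cycle.
\end{proof}

We now extend $d$ path systems at once, using all available edges. Indices of the sets $U_a$ are taken modulo $L$.

\begin{theorem}\label{thm:complete}
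Let $1/n\ll\eta\ll1/L\ll\nu\ll\alpha$, where $L$ is prime, and let $\alpha n\le d\le n$. Let $H$ be a digraph on $n$ vertices with a $k^2$-partition in which all edges are good and $|V_{i*}|=|V_{*i}|>0$ for all $i$. Let $U_1,\dots,U_L$ partition $V(H)$ with $|U_a\cap V_{ij}|=|V_{ij}|/L$ for all $a,i,j$. Let $Q_1,\dots,Q_d$ be balanced path systems on $V(H)$. Suppose that the following hold.
\begin{itemize}
\item[\rm(C1)] The pairs $ij$ with $|V_{ij}|\ge\nu n$ form a connected graph on $[k]$.
\item[\rm(C2)] All the graphs $H[V_{i*},V_{*i}]$ and $H[V_{i*}\cap U_a,V_{*i}\cap U_{a'}]$ are $\nu$-cut-dense. In the latter graphs all degrees are $d/L\pm\eta n$.
\item[\rm(C3)] $|V(Q_c)|\le\eta n$ for all $c$, and each vertex lies in at most $\eta n$ of the sets $V(Q_c)$.
\item[\rm(C4)] Each vertex $v$ is out-free in exactly $d_H^+(v)$ of the $Q_c$, and in-free in exactly $d_H^-(v)$ of them.
\item[\rm(C5)] There are disjoint sets $I_1,\dots,I_L\subseteq[d]$ of size at least $n/L^2$ such that $Q_c$ avoids $U_a\cup U_{a+1}$ for all $c\in I_a$.
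\end{itemize}
Then $H$ decomposes into sets $M_1,\dots,M_d$ such that each $Q_c\cup M_c$ is a Hamilton cycle.
\end{theorem}

\begin{proof}
By (C3) and (C4), all in- and outdegrees of $H$ lie between $d-\eta n$ and $d$. In particular $|V_{i*}|\ge\alpha n/2$ and $k\le2/\alpha$. Choose $\lambda$ and integers $r,t,m$ with
\[
\eta\ll\lambda\ll r/n\ll t/n\ll m/n\ll1/L .
\]
For $p=(i,a)$, put $A_p=V_{i*}\cap U_a$ and $B_p=V_{*i}\cap U_{a+1}$. These two sets are disjoint and have equal size, between $\alpha n/(2L)$ and $n/L$. Fix a bijection $\phi_p:B_p\to A_p$.

The sets $A_p\cap B_q$ form a $(kL)^2$-partition, which we call the \emph{fine} partition. We claim that
\begin{equation}\label{eq:fine}
\text{the pairs $pq$ with $|A_p\cap B_q|\ge\nu n/L$ form a connected graph.}
\end{equation}
Indeed, $(i,a)$ is joined to $(j,a-1)$ whenever $|V_{ij}|\ge\nu n$. Every $i$ has such a $j$, so these pairs $ij$ contain a directed cycle of some length $\ell\le k<L$, possibly a loop. For $i$ on this cycle, $(i,a)$ is connected to $(i,a-\ell)$. As $L$ is prime, it is connected to every $(i,a')$. Now (C1) gives \eqref{eq:fine}.

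By (C5), we can choose disjoint sets $I_p$ of $m$ colours such that $Q_c$ avoids $A_p\cup B_p$ for $c\in I_p$. These are the \emph{absorbing} colours. Call $t$ further colours \emph{cleaning} colours, and call the remaining $d_0=d-kLm-t$ colours \emph{main} colours.

\medskip\noindent\emph{Step 1: a reserve inside the pairs.}
Keep each edge of each $H[A_p,B_p]$ with probability $(m+t-2r)L/d$, and then discard all edges $\phi_p(y)y$ with $y\in B_p$. By Lemma~\ref{lem:cut}, we obtain $R\subseteq H$ in which all in- and outdegrees are $m+t-2r\pm2\eta n$ and each $R[A_p,B_p]$ is $(\nu m/n)$-cut-dense. No edge of $R$ is used before Step~4.

\medskip\noindent\emph{Step 2: the absorbing colours.}
For each $p$ and each $c\in I_p$ in turn, we extend $Q_c$ by unused edges of $H-R$ to a spanning path system that consists of one path from $y$ to $\phi_p(y)$ for each $y\in B_p$.

Let $H'$ be the unused part of $H-R$. Since $\Delta^0(H-H')\le(kL+2)m$, each $H'[V_{i*},V_{*i}]$ is $\nu/4$-cut-dense. We claim that
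\begin{equation}\label{eq:leave}
e_{H'}(S,V(H)\setminus S)\ge\nu^4n^2\quad\text{whenever }\alpha n/4\le|S|\le n-\alpha n/4 .
\end{equation}
Suppose not. In- and outdegrees in $H'$ differ by at most $\nu^4n$, so at most $3\nu^4n^2$ edges cross this cut in the two directions together. By cut-density, for each $i$, the set $S$ contains either at most $\nu^2n$ vertices of $V_{i*}\cup V_{*i}$ or all but at most $\nu^2n$ of them. By (C1), the same alternative holds for every $i$. This contradicts the bounds on $|S|$.

Now let $|Z|\le\nu^5n$, and let $y,x\notin Z$ be distinct. Run a breadth-first search from $y$ in $H'-Z$. After one step it has reached at least $\alpha n/2$ vertices. By \eqref{eq:leave}, it then gains at least $\nu^4n/2$ vertices per step until it misses fewer than $\alpha n/4$. At that point it contains an inneighbour of $x$. So $H'-Z$ has a path from $y$ to $x$ of length at most $3\nu^{-4}$.

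Write $B_p=\{y_1,\dots,y_h\}$ and $x_j=\phi_p(y_j)$. Since $4\nu^{-4}n/L\le\nu^5n$, we can greedily choose disjoint such paths from $y_j$ to $x_j$ for $2\le j\le h$, with interiors avoiding $V(Q_c)\cup A_p\cup B_p$. Add the auxiliary edges $x_jy_{j+1}$ for $j\in[h]$, where $y_{h+1}=y_1$. This gives a single path from $x_1$ to $y_1$, all of whose edges are good. Its union with $Q_c$ is a balanced path system meeting at most $5\nu^{-4}n/L$ vertices. As $1/L\ll\nu$, Lemma~\ref{lem:cut}(i) and (C1) show that Lemma~\ref{lem:ham} applies in $H'$. Deleting the edges $x_jy_{j+1}$ from the resulting Hamilton cycle leaves the required path system.

The colours in $I_p$ use no edge with tail in $A_p$ or head in $B_p$, and each vertex lies in exactly one $A_p$ and exactly one $B_q$. Every other colour will be completed to a Hamilton cycle before Step~5. So (C4) gives the following between any two completions.
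\begin{itemize}
\item[$(*)$] The number of unused outedges at $v$ equals $m$ plus the number of unfinished main and cleaning colours in which $v$ is out-free. The same holds for inedges.
\end{itemize}

\medskip\noindent\emph{Step 3: the main colours.}
Let $H_1$ be the unused part of $H-R$ after Step~2. By $(*)$, its in- and outdegrees are $d_0+2r\pm3\eta n$. Call $p=(i,a)$ and $q=(i',a')$ \emph{related} if $i=i'$. By (C2), we have $e_{H_1}(A_p,B_q)\ge\alpha^2n^2/(4L^2)$ for related $p,q$. Keep each edge of $H_1$ with probability $r/(d_0+2r)$. We obtain a second reserve $R'$ such that
\begin{itemize}
\item all in- and outdegrees of $R'$ are $r\pm4\eta n$;
\item each $R'[V_{i*},V_{*i}]$ is $\nu r/(8n)$-cut-dense;
\item $e_{R'}(A_p,B_q)\ge2rn/L^3$ for all related $p,q$.
\end{itemize}
The in- and outdegrees of $H_1-R'$ are $d_0+r\pm7\eta n$. By Theorem~\ref{thm:Alon}, this digraph decomposes into $d_0+r+\lceil8\eta n\rceil$ path systems, some possibly empty. Each vertex is out-free in at most $16\eta n$ of them and in-free in at most $16\eta n$ of them. Call one of these path systems \emph{long} if it has at most $\sqrt\eta\,n$ out-free vertices. All but at most $16\sqrt\eta\,n$ are long, so at least $d_0+r/2$ are long.

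We treat the main colours one at a time by a random process. We abandon the process if the used part of $R'$ ever has an in- or outdegree above $4\lambda n$. Let $c$ be the current colour and let $R''$ be the unused part of $R'$. Then $R''$ has in- and outdegrees $r\pm5\lambda n$, and each $R''[V_{i*},V_{*i}]$ is $\nu r/(32n)$-cut-dense.

Choose $F$ uniformly at random among the long path systems not chosen before. There are at least $r/2$ of them. Mark each edge of $F$ independently with probability $\lambda$. Delete from $F$ the marked edges and the edges meeting $V(Q_c)$, and let $Q$ be the union of $Q_c$ and the rest of $F$. Then $Q$ is a balanced path system. Define $X_i,Y_i$ for $Q$ as in Lemma~\ref{lem:ham}.

To check the hypotheses of that lemma, define a random set $Z$ of vertices of the bipartite graphs $R''[V_{i*},V_{*i}]$. For each marked edge $uv$, it contains $u$ as a tail and $v$ as a head. It also contains each tail or head not covered by $F$, independently with probability $\lambda$. Lemma~\ref{lem:cut}(iii) applies to $Z$ with blocks of size at most two, and gives a constant $\nu'$ depending only on $\nu r/n$. In particular $\lambda\ll\nu'$.

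The free tails and heads of $Q$ differ from $Z$ in at most $3\sqrt\eta\,n$ elements. So whp each $R''[X_i,Y_i]$ has at least $\lambda\alpha n/2$ vertices and degrees $\lambda r\pm6\lambda^2n$, and is $\nu'/4$-cut-dense by Lemma~\ref{lem:cut}(i). It is thus a $(\nu'/4,\sqrt\lambda)$-expander. Also, each vertex lies in $Z$ both as a tail and as a head with probability $\lambda^2$. By McDiarmid's inequality, whp $X_i\cap Y_j\ne\emptyset$ whenever $|V_{ij}|\ge\nu n$. Given $F$, we choose the marks conditioned on these events, which hold together with probability at least $1/2$. Lemma~\ref{lem:ham} then extends $Q$ to a Hamilton cycle by edges of $R''$.

It remains to show that the process is unlikely to be abandoned. An outedge of $R'$ at $v$ is used for colour $c$ only in one of the following cases.
\begin{itemize}
\item $v$ is out-free in $F$, or $v\in V(Q_c)$. This happens for at most $17\eta n$ colours in total.
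\item The successor of $v$ in $F$ lies in $V(Q_c)$. The successors of $v$ in different path systems are distinct, so this has probability at most $\eta n/(r/2)\le\lambda$, whatever the history.
\item The outedge of $v$ in $F$ is marked. This has probability at most $2\lambda$, whatever the history.
\end{itemize}
So the number of used outedges at $v$ is stochastically dominated by $17\eta n+\mathrm{Bin}(n,3\lambda)$, and likewise for inedges. By Chernoff's bound, whp the process finishes all main colours with all these numbers at most $4\lambda n$. Fix such an outcome.

\medskip\noindent\emph{Step 4: the cleaning colours.}
Let $J$ be the set of unused edges outside $R$. In this step $c$ ranges over the $t$ cleaning colours. By $(*)$, the multidigraph $R\cup J\cup\bigcup_cQ_c$ is $(m+t)$-regular. In particular $\Delta^0(J)\le3r$. Put $N_{pq}=e_J(A_p,B_q)$. This is zero unless $p$ and $q$ are related. If they are related, then $N_{pq}\ge rn/L^3$, since $J$ contains the unused part of $R'$.

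Write $\dv'$ for $\dv$ with respect to the fine partition. Since $|A_p|=|B_p|$ and $R$ is good in this partition, \eqref{eq:div} gives $\dv'(J)=-\sum_c\dv'(Q_c)$. Each $Q_c$ is balanced in the original partition, so $\dv'(Q_c)$ sums to zero over each class of related indices. Hence we can choose integers $z_c(p,q)\ge0$, for related $p,q$, with total at most $\eta n$ and with $\dv'(z_c)=-\dv'(Q_c)$.

Then $N-\sum_cz_c$ is a non-negative integer circulation on the indices $p$. Split it into $t$ parts by Lemma~\ref{lem:round}, and add $z_c$ to the $c$th part. The resulting numbers describe a partition of $J$ into sets $J_c$ with
\[
\dv'(Q_c\cup J_c)=0,\qquad e_{J_c}(A_p,B_q)\le2N_{pq}/t\quad\text{for all }p,q.
\]
In particular $|J_c|\le6rn/t$ and $|V(Q_c\cup J_c)|\le13rn/t$.

A \emph{conflict} is a pair of edges in some $Q_c\cup J_c$ that share a vertex and do not both lie in $Q_c$. Among the partitions with the prescribed numbers $e_{J_c}(A_p,B_q)$, choose one with the fewest conflicts. Suppose that $e\in J_c$ is in a conflict, and that $e$ goes from $A_p$ to $B_q$. At most $78r^2n/t$ edges of $J$ meet $V(Q_c\cup J_c)$. At most $13r$ colours $c'$ have an end of $e$ in $V(Q_{c'}\cup J_{c'})$, and their sets $J_{c'}$ contain at most $26rN_{pq}/t$ edges from $A_p$ to $B_q$. We have
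\[
78r^2n/t+26rN_{pq}/t\le(78L^3+26)(r/t)N_{pq}<N_{pq}.
\]
So some edge of $J$ from $A_p$ to $B_q$ is of neither kind. Exchanging its colour with that of $e$ reduces the number of conflicts, a contradiction.

Hence each $Q_c\cup J_c$ is a path system that is balanced in the fine partition. We extend these one at a time to Hamilton cycles, applying Lemma~\ref{lem:ham} to the fine partition and the unused part of $R$. Each time, $R$ has lost at most $t$ outedges and $t$ inedges at each vertex, and at most $13rn/t$ vertices are not free. Since $r/t$ and $t/n$ are both much smaller than $m/n$, the hypotheses follow from Step~1, Lemma~\ref{lem:cut}(i) and \eqref{eq:fine}.

\medskip\noindent\emph{Step 5: absorption.}
The unused edges now form a subdigraph $R^*$ of $R$, which is $m$-regular by $(*)$. Each $R^*[A_p,B_p]$ is therefore $m$-regular, and it is $\nu m/(4n)$-cut-dense by Lemma~\ref{lem:cut}(i). Its identification along $\phi_p$ has no loops, by Step~1. So Lemma~\ref{lem:ident} decomposes this identification into $m$ Hamilton cycles.

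Assign the corresponding perfect matchings from $A_p$ to $B_p$ to the $m$ colours of $I_p$. In each of these colours the paths from Step~2 join every $y\in B_p$ to $\phi_p(y)$. So the matching closes them into a Hamilton cycle. Every edge of $H$ has now been used exactly once.
\end{proof}

\section{Proofs of the main results}\label{sec:main}

We first combine the previous two sections. The resulting statement holds at every positive density.

\begin{lemma}\label{lem:main}
Let $1/n\ll\rho\ll\theta_0\ll\theta\ll\nu\ll\alpha,\xi$. Let $G$ be a $\xi$-cut-dense $d$-regular digraph on $n$ vertices with $d\ge\alpha n$. If $G$ has a splittable $(\nu,\rho,\theta_0,\theta)$-partition, then it has a Hamilton decomposition.
\end{lemma}

\begin{proof}
Choose $\mu$, $\nu_1$ and a prime $L$ with $\rho\ll\mu\ll1/L\ll\theta_0$ and $\theta\ll\nu_1\ll\nu$. Let $W_0$ be the set of vertices that meet more than $\mu n$ bad edges. Then $|W_0|\le2\rho n/\mu$.

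Consider the multidigraph on $[k]$ with an edge $ij$ for each vertex of $V_{ij}\setminus W_0$. The in- and outdegree of $i$ differ by at most $|b_i|+|W_0|$. So this multidigraph decomposes into directed cycles (including loops) and at most $\sum_i(|b_i|+|W_0|)$ paths. Discard the paths. Also discard fewer than $L$ copies of each cycle, so that the number of remaining copies is divisible by $L$. Let $W$ consist of $W_0$ and the vertices corresponding to discarded edges. Then $|W|\le\mu n$. The sets $V'_{ij}=V_{ij}\setminus W$ have sizes divisible by $L$, and $|V'_{i*}|=|V'_{*i}|$ for all $i$.

Let $H$ consist of the good edges of $G-W$. Its in- and outdegrees lie between $d-2\mu n$ and $d$, and each $H[V'_{i*},V'_{*i}]$ is $\nu/4$-cut-dense.

The pairs $ij$ with $|V'_{ij}|\ge\nu_1n$ form a connected graph on $[k]$. Otherwise, take a component $I$ and put $S=\bigcup_{i\in I}V_{i*}$. Both $S$ and its complement have at least $\alpha n/2$ vertices. A good edge leaving $S$ has its head in some $V_{ji}$ with $i\in I$ and $j\notin I$. So at most $(\rho+\mu+k^2\nu_1)n^2$ edges leave $S$, contradicting $\xi$-cut-density.

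Split each $V'_{ij}$ into $L$-tuples. Distribute each tuple among $U_1,\dots,U_L$ by an independent, uniformly random bijection. By Lemma~\ref{lem:cut}(iii), with blocks of size at most $2L$, whp every $H[V'_{i*}\cap U_a,V'_{*i}\cap U_{a'}]$ is $\nu_1$-cut-dense with degrees $d/L\pm3\mu n$.

Put $Z_a=U_a\cup U_{a+1}$. The expected number of edges of a large pool $P$ that meet $Z_a$ is at most $4|P|/L$. Each tuple meets at most $L\mu n$ edges of $P$, and each edge meets at most two tuples. By McDiarmid's inequality, this number exceeds $5|P|/L$ with probability at most $2\exp(-\theta/(L^3\mu))$. So we can fix an outcome with the properties above to which Lemma~\ref{lem:skeleton} applies. Let $Q_1,\dots,Q_d$ be the resulting path systems.

Every vertex of $W$ is an internal vertex of a path in every $Q_c$. Suppress these vertices, replacing each maximal subpath with non-empty interior in $W$ by an auxiliary edge. This does not change which vertices are in-free or out-free, so we obtain balanced path systems on $V(H)$. Condition (C4) holds because $G$ is $d$-regular and $H,Q_1,\dots,Q_d$ decompose $G$. Condition (C3) holds with $\eta=6\mu$, since each vertex outside $W$ meets at most $3\mu n$ edges of $G-H$. Conditions (C1), (C2) and (C5) were established above, with $\nu_1$ in place of $\nu$.

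Theorem~\ref{thm:complete} now extends the path systems to Hamilton cycles on $V(H)$ that use each edge of $H$ exactly once. Restoring $W$ gives a Hamilton decomposition of $G$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:quarter} and~\ref{thm:digraph}]
In Theorem~\ref{thm:quarter}, every set $S$ of at most $n/2$ vertices satisfies
\[
e(V(G)\setminus S,S)=e(S,V(G)\setminus S)\ge d|S|-|S|^2/2\ge\eps n|S| .
\]
So $G$ is $\xi$-cut-dense with $\xi=\eps$. In both theorems, apply Lemma~\ref{lem:structure} with $\alpha=1/4$, prescribing the hierarchy so that also $\nu\ll\eps,\xi$. By (P1), we have $k\le3$ in Theorem~\ref{thm:quarter} and $k\le2$ in Theorem~\ref{thm:digraph}.

If the partition is splittable, then $G$ has a Hamilton decomposition by Lemma~\ref{lem:main}. In particular it has no locked cycle.

Otherwise, by Lemma~\ref{lem:bundles}, the bad edges form a cycle $T$ of length $k$ whose types form a directed cycle on $[k]$. So $k=3$ in Theorem~\ref{thm:quarter} and $k=2$ in Theorem~\ref{thm:digraph}. We have $\dv(T)=0$, so $b=0$ by \eqref{eq:div}. Hence every $1$-factor $F$ satisfies $\dv(F\cap T)=\dv(F)=0$. This forces $F\cap T$ to be empty or equal to $T$, so $T$ is locked. Each $V_{i*}$ contains a vertex with no bad outedge. So $|V_{*i}|\ge d$ for all $i$, and $n\ge kd$.

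Finally, a regular digraph decomposes into $1$-factors by K\"onig's theorem, so some $1$-factor $F$ contains $T$. The digraph $G-F$ is $(d-1)$-regular and $\xi/2$-cut-dense. Our partition is a $(\nu/4,\rho,\theta_0,\theta)$-partition of $G-F$ with no bad edges. By Lemma~\ref{lem:main}, $G-F$ decomposes into $d-1$ Hamilton cycles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
Suppose that $G$ has no Hamilton decomposition. Apply the previous proof with $\eps=1/12$. It shows that $n=3d$, and gives a $9$-partition with $|V_{i*}|=|V_{*i}|=d$ whose bad edges form a triangle $T$. This triangle has exactly one tail $x_i$ in each $V_{i*}$ and exactly one head $y_i$ in each $V_{*i}$. By regularity, every pair in $V_{i*}\times V_{*i}$ other than $(x_i,y_i)$ is an edge of $G$, and $(x_i,y_i)$ is not.

Since $G$ has no loops, either $V_{ii}$ is empty or $V_{ii}=\{x_i\}=\{y_i\}$. Since $G$ has no $2$-cycles, we have $|V_{ij}||V_{ji}|\le2$ for $i\ne j$. The equalities $|V_{i*}|=|V_{*i}|$ give
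\[
|V_{12}|-|V_{21}|=|V_{23}|-|V_{32}|=|V_{31}|-|V_{13}|=:h .
\]
One of $V_{12}$ and $V_{13}$ has at least three vertices, and its opposite set is then empty. So $|h|\ge3$, and by relabelling we may assume $h\ge3$. It follows that $V_{21},V_{32},V_{13}$ are empty, that $V_{12},V_{23},V_{31}$ have size $h$, and that each $V_{ii}$ has size $d-h\in\{0,1\}$.

If $h=d$, then $T$ has one vertex in each of $V_{12},V_{31},V_{23}$. The good edges run through these three sets in this cyclic order, and $T$ runs the other way. So $G$ is $G_1(d)$. If $h=d-1$, then $T$ is a triangle on $V_{11}\cup V_{22}\cup V_{33}$, and all other edges are determined. Comparing with the sets $X_i,Y_i$ in the proof of Proposition~\ref{prop:examples}, we see that the two directions of $T$ give $G_2(d)$ and $G_3(d)$.
\end{proof}

\section{Conclusion}\label{sec:conc}

Theorem~\ref{thm:third} answers Problem~\ref{prob} for large $n$. The proof relies on Theorem~\ref{thm:robust} and says nothing about small $n$, where even Kelly's conjecture is open.

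For digraphs we have not determined the exact threshold. Proposition~\ref{prop:examples} shows that $d=n/2$ is not enough. Theorem~\ref{thm:digraph} shows that $d>n/2$ is enough when $G$ is cut-dense. The remaining case is that of digraphs close to two disjoint complete digraphs, where every colour must also receive a path between the two halves. Does every large $d$-regular digraph with $d>n/2$ have a Hamilton decomposition?

Lemma~\ref{lem:main} applies at all positive densities, and only Lemma~\ref{lem:bundles} uses $k\le3$. It would be interesting to describe the partitions that are not splittable for larger $k$. This would be a step towards characterising all large cut-dense regular digraphs that have a Hamilton decomposition.

\end{document}
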